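\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\newcommand\bA{{\mathbf A}}
\newcommand\bB{{\mathbf B}}
\newcommand\bC{{\mathbf C}}
\newcommand\bD{{\mathbf D}}
\newcommand\bE{{\mathbf E}}
\newcommand\bG{{\mathbf G}}
\newcommand\bH{{\mathbf H}}
\newcommand\bK{{\mathbf K}}
\newcommand\bL{{\mathbf L}}
\newcommand\bM{{\mathbf M}}
\newcommand\bN{{\mathbf N}}
\newcommand\bP{{\mathbf P}}
\newcommand\bQ{{\mathbf Q}}
\newcommand\bR{{\mathbf R}}
\newcommand\bS{{\mathbf S}}
\newcommand\bT{{\mathbf T}}
\newcommand\bU{{\mathbf U}}
\newcommand\bV{{\mathbf V}}
\newcommand\bY{{\mathbf Y}}
\newcommand\bGa{{\boldsymbol\Gamma}}
\newcommand\cL{{\mathcal L}}
\newcommand\cS{{\mathcal S}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\Gun{{\bG^1}}
\newcommand\Kun{{\bK^1}}
\newcommand\Lun{{\bL^1}}
\newcommand\Mun{{\bM^1}}
\newcommand\Gm{{\mathbb G_m}}
\newcommand\BF{{\mathbb F}}
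\newcommand\BQ{{\mathbb Q}}
\newcommand\BZ{{\mathbb Z}}
\newcommand\inv{^{-1}}
\newcommand\lexp[2]{{}^{#1}{#2}}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Trace{Trace}

\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\title[The Mackey formula by counting points]
{The Mackey formula for disconnected reductive groups by counting points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We give a short proof, by counting points, of the Mackey formula of Digne and
Michel for a component of a disconnected reductive group over a finite field.
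The proof needs no assumption on the Levi subgroups or on the field.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}
Let $\Gun$ be a component of a linear algebraic group over $\overline\BF_q$
whose identity component $\bG$ is reductive. Suppose that the group is defined
over $\BF_q$ and that the Frobenius endomorphism $F$ stabilizes $\Gun$. Digne
and Michel extended Lusztig induction to this setting in \cite{DM94}. The
theorem of their sequel \cite[Theorem 2.6]{DM15} is the Mackey formula for two
``Levis'' of $\Gun$, assuming either that both come from $F$-stable parabolic
subgroups or that one is a ``torus''. The two cases have separate proofs, which
adapt sections 3 and 4 of \cite{DM94}.

For connected groups these two cases are due to Deligne \cite[2.5]{LS} and to
Deligne and Lusztig \cite[Theorem 7]{DL83}. The formula for arbitrary Levi
subgroups was proved for large $q$ by Bonnaf\'e \cite{Bo}, for $q>2$ by
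Bonnaf\'e and Michel \cite{BM} with the help of a computer, and in further cases
by Taylor \cite{Ta}. Cotner \cite{Co} has recently proved it for all connected
groups. He reduces to large $q$ by the Glauberman correspondence, using the
independence of the parabolic subgroup, which Gaitsgory, Rozenblyum and
Varshavsky \cite[Theorem 8.7.2]{GRV} obtained from categorical traces. For
groups whose component group consists of semi-simple elements, C\'ia \cite{Ci}
deduces a Mackey formula from the connected one, under a normality assumption.

We give one argument for both cases of the theorem of Digne and Michel, and it
proves the formula for any two ``Levis''. It rests on Lang's theorem, the trace
formula, and the description of the intersection of two parabolic subgroups. No
known case of the Mackey formula is used. As far as we know, the unrestricted
formula is new for a general component $\Gun$.

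The idea is as follows. Let $\bU$ and $\bV$ be the unipotent radicals of the two
parabolic subgroups, and let $\cS$ be the set whose double cosets index the
formula. The left-hand side of the formula counts points of
$$\cZ=\{g\in\bG\mid F(g)\in\bU g\bV\},$$
and the right-hand side counts points of $\cZ\cap\cS$. The rest of $\cZ$ is a
disjoint union of one-dimensional orbits of tori, which contribute nothing.

In section \ref{prel} we fix notation and recall standard facts. In section
\ref{lang} we prove a variant of Lang's theorem; it is needed only to go beyond
the two cases of \cite{DM15}. In section \ref{mackey} we prove the formula.
Finally, in section \ref{qc} we rewrite its index set in terms of a
quasi-central element, which gives the statement of \cite{DM15}.

\section{Preliminaries}\label{prel}
Bold letters without an exponent denote connected groups unless otherwise
stated, and the exponent $1$ denotes a coset. We write $\lexp xg=xgx\inv$,
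$g^x=x\inv gx$ and $\cL(g)=g\inv F(g)$. A class function on $(\Gun)^F$ is a
complex function invariant under $\bG^F$-conjugacy.

A ``Levi'' of $\Gun$ is a nonempty set $\Lun=N_\Gun(\bL\subset\bP)$, where
$\bP=\bU\rtimes\bL$ is a Levi decomposition of a parabolic subgroup of $\bG$.
It is a coset of $\bL$, and is called a ``torus'' when $\bL$ is a maximal torus.
Suppose that $\Lun$ is $F$-stable, and let
$\bY^\bG_\bU=\{y\in\bG\mid\cL(y)\in\bU\}$. For $g\in(\Gun)^F$ and
$l\in(\Lun)^F$, let $t^\bG_\bU(g,l)$ be the trace of $y\mapsto gyl\inv$ on the
alternating sum $H^*_c(\bY^\bG_\bU)$ of the $\ell$-adic cohomology groups with
compact support, where $\ell\nmid q$. This is an integer \cite[3.3]{DL76}, so the
inverse map has the same trace. Thus \cite[Definition 2.4]{DM15} reads as
follows.

\begin{definition}\label{RLG}
Lusztig induction and restriction are the adjoint maps on class functions given
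by
$$\begin{aligned}
(R_\Lun^\Gun f)(g)&=|\bL^F|\inv\sum_{l\in(\Lun)^F}t^\bG_\bU(g,l)f(l),\\
(\lexp*R_\Lun^\Gun f)(l)&=|\bG^F|\inv\sum_{g\in(\Gun)^F}t^\bG_\bU(g,l)f(g).
\end{aligned}$$
\end{definition}

As in \cite[3.3]{DL76}, we compute traces from numbers of points. In the sequel
$\lim$ denotes the limit in $\BQ_\ell$ as $n$ runs through $1!,2!,3!,\ldots$ In
particular $\lim(q^n-1)=0$.

\begin{lemma}\label{limit}
Let $X$ be a variety on which $F^{n_0}$ is a Frobenius endomorphism, and let
$\gamma$ be an automorphism of finite order of $X$ commuting with $F^{n_0}$.
Then $\Trace(\gamma\mid H^*_c(X))=\lim|X^{\gamma F^n}|$.
\end{lemma}
\begin{proof}
If $n_0$ divides $n$, then $\gamma F^n$ is a Frobenius endomorphism, so the
trace formula gives $|X^{\gamma F^n}|=\Trace(\gamma F^n\mid H^*_c(X))$. Now
$F^{n_0}$ acts invertibly on the lattice $H^i_c(X,\BZ_\ell)/\text{torsion}$, and
$\GL_r(\BZ_\ell)$ is profinite. Hence $F^n$ tends to the identity.
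\end{proof}

We use the following way of counting fixed points on a quotient. Let a finite
group $\Delta$ act freely on a set $Y$, let $\Phi$ be a map from $Y/\Delta$ to
itself, and let $\Psi:Y\to Y$ lift $\Phi$. Then
\begin{equation}\label{quotient}
|\Delta|\inv\sum_{\delta\in\Delta}|Y^{\delta\Psi}|=|(Y/\Delta)^\Phi|,
\end{equation}
since a point of $Y$ is fixed by exactly one $\delta\Psi$ if its image is fixed
by $\Phi$, and by none otherwise.

Now let $\bP=\bU\rtimes\bL$ and $\bQ=\bV\rtimes\bM$ be two parabolic subgroups,
and put
$$\cS=\cS_\bG(\bL,\bM)=\{x\in\bG\mid\bL\cap\lexp x\bM
\text{ contains a maximal torus of }\bG\}.$$
The following facts are standard; see \cite[2.1 and 5.6]{DM91}.
\begin{proposition}\label{parabolics}\leavevmode
\begin{enumerate}
\item[(i)] The group $\bP\cap\bQ$ contains a maximal torus of $\bG$, and
$(\bP\cap\bQ)\bU$ is a parabolic subgroup. Each double coset $\bP g\bQ$ meets
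$\cS$ in exactly one double coset $\bL x\bM$. In particular $\bG=\bU\cS\bV$.
\item[(ii)] Suppose that $\bK=\bL\cap\bM$ contains a maximal torus of $\bG$. Then
$$\bP\cap\bQ=(\bU\cap\bV)(\bL\cap\bV)(\bM\cap\bU)\bK,$$
and the four factors are connected. The groups
$\bL\cap\bQ=(\bL\cap\bV)\rtimes\bK$ and $\bM\cap\bP=(\bM\cap\bU)\rtimes\bK$ are
parabolic subgroups of $\bL$ and $\bM$, with Levi subgroup $\bK$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{UV}
In the situation of \ref{parabolics}(ii), let $\alpha\in\bL$ and $\beta\in\bM$.
Then $\alpha\beta\inv\in\bU\bV$ if and only if there is a $k\in\bK$, necessarily
unique, with $\alpha\in(\bL\cap\bV)k$ and $\beta\in(\bM\cap\bU)k$.
\end{lemma}
\begin{proof}
The first condition says that $\bU\alpha$ meets $\bV\beta$, that is, that
$(\alpha,\beta)$ is in the image of
$\bP\cap\bQ\to\bP/\bU\times\bQ/\bV=\bL\times\bM$. This map sends an element
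$wvuk$, factorized as in \ref{parabolics}(ii), to $(vk,uk)$.
\end{proof}

Finally, for any ``Levi'' $\Lun$,
\begin{equation}\label{cochar}
\text{there is a cocharacter $\lambda$ of $Z(\bL)^0$, fixed by $\Lun$, with
$C_\bG(\lambda)=\bL$.}
\end{equation}
Indeed, take a cocharacter of $Z(\bL)^0$ whose weights on the Lie algebra of
$\bU$ are positive, and sum it over its orbit under the finite group
$\langle\Lun\rangle/\bL$.

\section{Lang's theorem in a non-rational parabolic subgroup}\label{lang}
The sequence of parabolic subgroups in the next proof is a variant of the one
introduced by B\'edard \cite{Be} (see also \cite{Lu}). The same device is at the
root of the theory of zip data \cite{PWZ}. The end of the proof is Lang's own
argument.

\begin{proposition}\label{Lang}
Let $\bGa$ be a connected reductive group with Frobenius endomorphism $F$. Let
$\bR$ be any parabolic subgroup of $\bGa$, with unipotent radical $\bN$. For each
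$t$ in the radical of $\bR$ there is an $e\in\bR$ with $\cL(e)\in t\bN$.
\end{proposition}
\begin{proof}
Put $\bR_0=\bR$ and $\bR_{i+1}=(\bR\cap F\inv(\bR_i))\bN$. These subgroups are
parabolic by \ref{parabolics}(i), and they decrease, by induction on $i$. So
they stabilize at a parabolic subgroup $\bR'=(\bR\cap F\inv(\bR'))\bN$.

Let $\bC$ be a Levi subgroup of $\bR$ containing a maximal torus of
$\bR\cap F\inv(\bR')$, and put $\bD=\bC\cap F\inv(\bR')$. By
\ref{parabolics}(ii), the isomorphism $\bC\to\bR/\bN$ restricts to an
isomorphism $\bD\to\bR'/\bN$. As $F(\bD)\subset\bR'$, the group $\bD$ acts on the
right on $\bR'/\bN$ by $x\mapsto d\inv xF(d)$. The differential of $F$ is zero,
so each orbit map has bijective differential at $d=1$. Hence all orbits are
open, and since $\bR'/\bN$ is connected there is only one. The group $\bR'$
contains a Borel subgroup of $\bR$, hence contains $t$. Thus $t\bN$ is in the
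orbit of $1$.
\end{proof}

\section{The Mackey formula}\label{mackey}
Let $\Lun=N_\Gun(\bL\subset\bP)$ and $\Mun=N_\Gun(\bM\subset\bQ)$ be $F$-stable
``Levis''. Let $\cS_1$ be the set of $x\in\cS$ such that
$\Lun\cap\lexp x\Mun$ is not empty. For $x\in\cS_1$ this intersection is a coset
of $\bL\cap\lexp x\bM$ which normalizes $\bL\cap\lexp x\bQ$ and
$\bP\cap\lexp x\bM$. So it is a ``Levi'' of $\Lun$ and of $\lexp x\Mun$, for these
two parabolic subgroups respectively. They are the ones used on the right-hand
side below.

\begin{theorem}\label{main}
For any two $F$-stable ``Levis'' $\Lun$ and $\Mun$ of $\Gun$ we have
$$\lexp*R_\Lun^\Gun\circ R_\Mun^\Gun=
\sum_{x\in[\bL^F\backslash\cS_1^F/\bM^F]}
R^\Lun_{\Lun\cap\lexp x\Mun}\circ
\lexp*R^{\lexp x\Mun}_{\Lun\cap\lexp x\Mun}\circ\ad x.$$
\end{theorem}

The quotient of a product of two Deligne-Lusztig varieties by $\bG^F$, and the
idea of discarding parts of it by a torus action, come from Deligne and Lusztig
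\cite[\S6]{DL76}, \cite{DL83}. The classical argument attaches one torus to each
Bruhat cell and makes it act on an auxiliary variety above that cell. Here the
tori act by translation on a subset of $\bG$ itself, and they are allowed to vary
with the double coset $\bU g\bV$.

\begin{proof}
By Definition \ref{RLG}, the left-hand side sends $f$ to the function
$l\mapsto|\bM^F|\inv\sum_{m\in(\Mun)^F}\kappa(l,m)f(m)$, where
$$\kappa(l,m)=|\bG^F|\inv\sum_{h\in(\Gun)^F}t^\bG_\bU(h,l)\,t^\bG_\bV(h,m).$$
The term indexed by $x$ has the same form with $\kappa$ replaced by
$$\kappa_x(l,m)=|\bK^F|\inv\sum_{k\in(\Kun)^F}
t^\bL_{\bL\cap\lexp x\bV}(l,k)\,t^{\lexp x\bM}_{\lexp x\bM\cap\bU}(\lexp xm,k),$$
where $\bK=\bL\cap\lexp x\bM$ and $\Kun=\Lun\cap\lexp x\Mun$. We fix $l$ and $m$,
and prove that $\kappa(l,m)=\sum_x\kappa_x(l,m)$.

Choose $\lambda$ as in (\ref{cochar}). We only consider those $n$ for which
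$\bU$, $\bV$ and $\lambda$ are defined over $\BF_{q^n}$; this includes all large
factorials. For $g\in\bG$ put
$$\Phi(g)=lF^n(g)m\inv.$$
The map $\Phi$ commutes with $F$ and permutes the double cosets $\bU g\bV$. So it
stabilizes $\cZ=\{g\in\bG\mid F(g)\in\bU g\bV\}$, as well as $\cS$. Since
$\lim(q^n-1)=0$, the theorem results from the next three lemmas.

\begin{lemma}\label{left}
We have $\kappa(l,m)=\lim|\cZ^\Phi|$.
\end{lemma}
\begin{proof}
By Lang's theorem, $(y,y')\mapsto(y\inv y',\cL(y))$ identifies
$\bG^F\backslash(\bY^\bG_\bU\times\bY^\bG_\bV)$ with
$$\tilde\cZ=\{(g,u)\in\bG\times\bU\mid uF(g)\in g\bV\}.$$
For $h\in(\Gun)^F$, the maps $(y,y')\mapsto(hF^n(y)l\inv,hF^n(y')m\inv)$ all lift
the map $\tilde\Phi(g,u)=(\Phi(g),lF^n(u)l\inv)$. Thus
$\kappa(l,m)=\lim|\tilde\cZ^{\tilde\Phi}|$ by Lemma \ref{limit} and
(\ref{quotient}).

The first projection maps $\tilde\cZ$ onto $\cZ$. The fibre above $g$ is a coset
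of $\bU\cap\lexp g\bV$, a unipotent group which is connected by Proposition
\ref{parabolics}. If $\Phi(g)=g$, this coset is stable under $\ad l\circ F^n$,
which is a Frobenius endomorphism over $\BF_{q^n}$. Its number of fixed points is
then a power of $q^n$. Hence
$|\tilde\cZ^{\tilde\Phi}|\equiv|\cZ^\Phi|\pmod{q^n-1}$.
\end{proof}

\begin{lemma}\label{right}
We have $\sum_x\kappa_x(l,m)=\lim|(\cZ\cap\cS)^\Phi|$.
\end{lemma}
\begin{proof}
If $g\in\cZ\cap\cS$, then $F(g)\in\bP g\bQ\cap\cS=\bL g\bM$. So $\cZ\cap\cS$ lies
in the union of the $F$-stable double cosets of $\cS$. The stabilizers of
$\bL\times\bM$ on $\cS$ are connected, so by Lang's theorem these double cosets
are the $\bL x\bM$ with $x\in[\bL^F\backslash\cS^F/\bM^F]$. Such a double coset
is $\Phi$-stable if and only if $lxm\inv\in\bL x\bM$, that is, $x\in\cS_1$. It
remains to prove that $\kappa_x(l,m)=\lim|(\cZ\cap\bL x\bM)^\Phi|$ for
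$x\in\cS_1^F$. Translating on the right by $x\inv$ and conjugating $\bQ$, $\Mun$
and $m$ by $x$, we may assume that $x=1$.

Let $a\in\bL$ and $b\in\bM$. As $\bU ab\inv\bV=a\bU\bV b\inv$, we have
$ab\inv\in\cZ$ if and only if $\cL(a)\cL(b)\inv\in\bU\bV$. By Lemma \ref{UV} this
means that
$$\cL(a)\in(\bL\cap\bV)k\quad\text{and}\quad\cL(b)\in(\bM\cap\bU)k$$
for a unique $k\in\bK$. The pairs with the same product $ab\inv$ are the
$(ac,bc)$ with $c\in\bK$, and for such a pair $k$ becomes $c\inv kF(c)$. By
Lang's theorem in $\bK$, those with $k=1$ form one $\bK^F$-orbit. Therefore
$(a,b)\mapsto ab\inv$ induces a bijection
$$(\bY^\bL_{\bL\cap\bV}\times\bY^\bM_{\bM\cap\bU})/\bK^F\longrightarrow
\cZ\cap\bL\bM.$$
For $k\in(\Kun)^F$, the maps $(a,b)\mapsto(lF^n(a)k\inv,mF^n(b)k\inv)$ all lift
$\Phi$. We conclude by Lemma \ref{limit} and (\ref{quotient}).
\end{proof}

\begin{lemma}\label{rest}
The number $|(\cZ-\cS)^\Phi|$ is divisible by $q^n-1$.
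\end{lemma}
\begin{proof}
Put $\bS=Z(\bL)^0$. The group $\bGa=\bS\times\bM$ acts on $\bG$ by
$(z,b)\cdot g=zgb\inv$. It stabilizes $\cS$ and permutes the double cosets
$\bU g\bV$. Let $\bA(g)$ be the stabilizer of $\bU g\bV$ in $\bGa$. We partition
$\cZ$ into the sets $\cZ_\bA=\{g\in\cZ\mid\bA(g)=\bA\}$. Fix $\bA$ such that
$\cZ_\bA$ has a $\Phi$-fixed point, and put
$$\bE=\{e\in N_\bGa(\bA)\mid\cL(e)\in\bA\}.$$
This is a closed, possibly disconnected, subgroup of $\bGa$. It stabilizes
$\cZ_\bA$: for $e\in\bE$ and $g\in\cZ_\bA$ we have $\bA(e\cdot g)=\lexp e\bA=\bA$
and
$$F(e\cdot g)=e\cL(e)\cdot F(g)\in e\cL(e)\cdot\bU g\bV=\bU(e\cdot g)\bV.$$

We claim that the first projection maps $\bE$ onto $\bS$. Since
$\bG=\bU\cS\bV$, we have $\bA=\bA(x)$ for some $x\in\cS$. The pair $(z,b)$ is in
$\bA$ if and only if $z\,(\lexp xb)\inv\in\bU\,\lexp x\bV$. As $\bS$ is central
in $\bL$ and contained in $\bL\cap\lexp x\bM$, Lemma \ref{UV} gives
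$$\bA=\{(z,b)\in\bGa\mid b\in(\bM\cap\bU^x)z^x\}.$$
Let $\bR=\bS\times(\bM\cap\bP^x)$, a parabolic subgroup of $\bGa$ with unipotent
radical $\bN=1\times(\bM\cap\bU^x)$. Then $\bN\subset\bA\subset\bR$, and
$\bA/\bN$ is a central torus of $\bR/\bN$ which projects onto $\bS$. So $\bR$
normalizes $\bA$, and Proposition \ref{Lang} shows that $\cL(\bE)$ meets every
coset of $\bN$ in $\bA$. The projection of $\bE$ is thus a closed subgroup of
$\bS$ which $\cL$ maps onto $\bS$. It has the dimension of $\bS$, whence the
claim.

Let $\varphi=\ad(l,m)\circ F^n$, a Frobenius endomorphism of $\bGa$ over
$\BF_{q^n}$. It commutes with $F$ and satisfies
$\Phi(e\cdot g)=\varphi(e)\cdot\Phi(g)$. Since $\cZ_\bA$ has a $\Phi$-fixed
point, $\varphi$ stabilizes $\bA$, hence $\bE$. Let $\bT$ be a $\varphi$-stable
maximal torus of $\bE^0$. By the claim it projects onto $\bS$, so a positive
multiple of $\lambda$ lifts to a cocharacter of $\bT$. On cocharacters of $\bT$
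and of $\bS$, the map $\varphi$ is $q^n$ times an automorphism of finite order,
and this automorphism fixes $\lambda$. Summing the lift over its orbit, we get
$\nu:\Gm\to\bE$ which projects to a positive multiple of $\lambda$ and satisfies
$\varphi(\nu(t))=\nu(t^{q^n})$.

Let $\Gm$ act on $\cZ_\bA-\cS$ through $\nu$. It has no fixed point. Indeed, if
it fixes $g$, then the image of $\lambda$ lies in $\lexp g\bM$, hence in a
maximal torus of $\lexp g\bM$; this torus is contained in $C_\bG(\lambda)=\bL$,
so $g\in\cS$. Now let $g\in\cZ_\bA-\cS$ be $\Phi$-fixed, with stabilizer of order
$d$ in $\Gm$. The point $\nu(t)\cdot g$ is $\Phi$-fixed if and only if
$t^{q^n-1}$ is in this stabilizer, which happens for $d(q^n-1)$ values of $t$.
So each $\Gm$-orbit in $\cZ_\bA-\cS$ has either $0$ or $q^n-1$ points fixed by
$\Phi$. Summing over the orbits and over $\bA$ gives the lemma.
\end{proof}
This completes the proof of the theorem.
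\end{proof}

\begin{remark}
In the two cases of \cite{DM15}, the usual Lang theorem can replace Proposition
\ref{Lang}. If $\bP$ and $\bQ$ are $F$-stable, then $\bU g\bV$ is $F$-stable for
$g\in\cZ$. So is $\bA$, and $\cL(\bA)=\bA$. If $\bM$ is a torus, then so is
$\bGa$, and $\bE=\cL\inv(\bA)$. The case where $\bL$ is a torus follows by
adjunction.
\end{remark}

\begin{example}
Take $\Gun=\bG=\SL_2$, with $F$ sending
$\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ to
$\left(\begin{smallmatrix}d^q&-c^q\\-b^q&a^q\end{smallmatrix}\right)$. Let
$\bL=\bM$ be the diagonal torus, which is not split, and let $\bP=\bQ$ be upper
triangular. Then $\cZ$ is the union of $\bL^F$ and of the surface
$$c=-b^q\ne0,\qquad ad=1-b^{q+1}.$$
The group $\Gm$ acts on this surface by $(a,d)\mapsto(t^2a,t^{-2}d)$. Its fixed
points, together with $\bL^F$, form $\cZ\cap\cS=N_\bG(\bL)^F$.
\end{example}

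The usual argument now shows that the choices of parabolic subgroups do not
matter. For connected groups this is \cite[Theorem 8.7.2]{GRV}.
\begin{corollary}\label{independent}
The maps $R_\Lun^\Gun$ and $\lexp*R_\Lun^\Gun$ do not depend on the choice of
$\bP$ such that $\Lun=N_\Gun(\bL\subset\bP)$.
\end{corollary}
\begin{proof}
We use induction on $\dim\bG$, and may assume that $\bL\ne\bG$. Let $R$ and $R'$
be the induction maps for two choices. For $\Mun=\Lun$, the right-hand side of
Theorem \ref{main} is independent of all choices by induction. Hence the four
scalar products of $Rf$ or $R'f$ with $Rf$ or $R'f$ are equal, and $Rf-R'f$ has
norm $0$. The statement for restriction follows by adjunction.
\end{proof}

\section{The formula in terms of a quasi-central element}\label{qc}
An element of $\Gun$ is quasi-semi-simple if it lies in a ``torus''. It is
quasi-central if, among such elements, its centralizer in $\bG$ has the largest
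dimension. As in \cite{DM15}, let $\sigma\in\Gun$ be quasi-central and induce an
automorphism of $\bG$ commuting with $F$. The element $\sigma$ itself need not be
rational. We write $\bG^{\sigma0}$ for the identity component of its centralizer
in $\bG$, and use the same notation for subgroups.

We need the following structural facts \cite[1.8 and 1.15]{DM94}. The group
$\bH=\bG^{\sigma0}$ is reductive. The centralizer in $\bG$ of a maximal torus of
$\bH$ is a maximal torus $\bT$ of $\bG$, contained in a $\sigma$-stable Borel
subgroup $\bB$. If $W=N_\bG(\bT)/\bT$, the Weyl group of $\bH$ identifies with
$W^\sigma$.

\begin{theorem}\label{DM}
If the $F$-stable ``Levis'' $\Lun$ and $\Mun$ contain $\sigma$, then
$$\lexp*R_\Lun^\Gun\circ R_\Mun^\Gun=\sum_x
R^\Lun_{\Lun\cap\lexp x\Mun}\circ
\lexp*R^{\lexp x\Mun}_{\Lun\cap\lexp x\Mun}\circ\ad x,$$
where $x$ runs over representatives of
$(\bL^{\sigma0})^F\backslash
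\cS_{\bG^{\sigma0}}(\bL^{\sigma0},\bM^{\sigma0})^F/(\bM^{\sigma0})^F$. In
particular \cite[Theorem 2.6]{DM15} holds, and its two alternative assumptions
can be dropped.
\end{theorem}
\begin{proof}
Choose cocharacters $\lambda$ and $\mu$ for $\Lun$ and $\Mun$ as in
(\ref{cochar}). They are fixed by $\sigma$, so they take values in $\bH$. As
centralizers of tori in $\bH$ are connected, we have
$\bL^{\sigma0}=C_\bH(\lambda)$ and $\bM^{\sigma0}=C_\bH(\mu)$. An element $x$ is
in $\cS$ if and only if $\lambda$ commutes with $\lexp x\mu$, and the same
criterion applies in $\bH$. Hence
$\cS_\bH(\bL^{\sigma0},\bM^{\sigma0})=\cS\cap\bH\subset\cS_1$, and inclusion gives
a map
\begin{equation}\label{cosets}
\bL^{\sigma0}\backslash(\cS\cap\bH)/\bM^{\sigma0}\longrightarrow
\bL\backslash\cS_1/\bM
\end{equation}
which commutes with $F$. The stabilizers are connected on both sides, so by
Lang's theorem the $F$-stable double cosets correspond to the double cosets of
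rational points. By Theorem \ref{main} it is enough to show that (\ref{cosets})
is bijective.

This no longer involves $F$. After conjugating $\Mun$ by an element of $\bH$, we
may assume that $\lambda$ and $\mu$ take values in one maximal torus of $\bH$.
Take $\bT$, $\bB$ and $W$ as above, and let $W_\bL$ be the stabilizer of
$\lambda$ in $W$. The map $x\mapsto\lexp x\mu$ identifies
$\bL\backslash\cS/\bM$ with the set of $\bL$-classes of those conjugates of $\mu$
which take values in $\bL$, that is, with the set of $W_\bL$-orbits on $W\mu$. We
have $x\in\cS_1$ if and only if some element of $\bL\sigma$ fixes $\lexp x\mu$.
So the target of (\ref{cosets}) is the set of $\sigma$-stable $W_\bL$-orbits on
$W\mu$. In the same way, its source is the set of $W_\bL^\sigma$-orbits on
$W^\sigma\mu$.

Let $W'$ be $W$ or $W_\bL$, with the $\sigma$-stable positive system defined by
$\bB$. A $\sigma$-stable $W'$-orbit of cocharacters has a unique dominant element
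$\xi$, which is therefore fixed by $\sigma$. Every element of the orbit is $w\xi$
for a unique shortest $w\in W'$, and $w$ is fixed by $\sigma$ if $w\xi$ is. So
the $\sigma$-fixed elements of the orbit form exactly one $(W')^\sigma$-orbit.
For $W'=W$ this gives $(W\mu)^\sigma=W^\sigma\mu$. For $W'=W_\bL$ it then gives
the bijectivity of (\ref{cosets}).
\end{proof}

\begin{thebibliography}{GRV26}
\bibitem[B\'e85]{Be} R.~B\'edard, On the Brauer liftings for modular
representations, {\sl J. Algebra \bf 93} (1985), 332--353.

\bibitem[Bo98]{Bo} C.~Bonnaf\'e, Formule de Mackey pour $q$ grand,
{\sl J. Algebra \bf 201} (1998), 207--232.

\bibitem[BM11]{BM} C.~Bonnaf\'e and J.~Michel, Computational proof of the Mackey
formula for $q>2$, {\sl J. Algebra \bf 327} (2011), 506--526.

\bibitem[Ci24]{Ci} S.~C\'ia, Mackey formula for disconnected reductive groups,
arXiv:2403.13407 (2024).

\bibitem[Co26]{Co} S.~Cotner, Base change and the Mackey formula in
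Deligne--Lusztig theory, arXiv:2609.22331 (2026).

\bibitem[DL76]{DL76} P.~Deligne and G.~Lusztig, Representations of reductive
groups over finite fields, {\sl Ann. of Math. \bf 103} (1976), 103--161.

\bibitem[DL83]{DL83} P.~Deligne and G.~Lusztig, Duality for representations of a
reductive group over a finite field II, {\sl J. Algebra \bf 81} (1983), 540--545.

\bibitem[DM91]{DM91} F.~Digne and J.~Michel, Representations of finite groups of
Lie type, {\sl LMS Student Texts \bf 21} (1991).

\bibitem[DM94]{DM94} F.~Digne and J.~Michel, Groupes r\'eductifs non connexes,
{\sl Ann. Sci. \'Ecole Norm. Sup. \bf 27} (1994), 345--406.

\bibitem[DM15]{DM15} F.~Digne and J.~Michel, Complements on disconnected
reductive groups, {\sl Pacific J. Math. \bf 279} (2015), 203--228. Numbering as
in arXiv:1502.06751.

\bibitem[GRV26]{GRV} D.~Gaitsgory, N.~Rozenblyum and Y.~Varshavsky, Applications
of (higher) categorical trace II: Deligne-Lusztig theory, arXiv:2603.26957
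(2026).

\bibitem[Lu07]{Lu} G.~Lusztig, A class of perverse sheaves on a partial flag
manifold, {\sl Represent. Theory \bf 11} (2007), 122--171.

\bibitem[LS79]{LS} G.~Lusztig and N.~Spaltenstein, Induced unipotent classes,
{\sl J. London Math. Soc. \bf 19} (1979), 41--52.

\bibitem[PWZ11]{PWZ} R.~Pink, T.~Wedhorn and P.~Ziegler, Algebraic zip data,
{\sl Doc. Math. \bf 16} (2011), 253--300.

\bibitem[Ta18]{Ta} J.~Taylor, On the Mackey formula for connected centre groups,
{\sl J. Group Theory \bf 21} (2018), 439--448.
\end{thebibliography}
\end{document}
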